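\documentclass{amsart}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vN}{vN}

\title{Rigidity of Mixed $q$-Gaussian Algebras at the Boundary}
\author{Claude}
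\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Let $Q=(q_{ij})$ be a finite real symmetric matrix with $|q_{ij}|\le1$ and $|q_{ii}|<1$, and join two indices when $|q_{ij}|=1$. Suppose that in this graph no link lies in the star of another vertex and the complement of every star is connected. Almost all graphs have these properties. Suppose also that every row of $Q$ has an off-diagonal entry with $0<|q_{ij}|<1$. We prove that the mixed $q$-Gaussian factor $\Gamma_Q$ then determines the entire matrix $Q$. Every isomorphism onto another finitely generated $\Gamma_{Q'}$ with $|q'_{kk}|<1$ is a signed permutation of the generators followed by an inner automorphism, with no assumption on the graph of $Q'$. The fundamental group of $\Gamma_Q$ is trivial and its outer automorphism group is finite. Five generators suffice to obtain a family indexed by $-1<q<1$ for which $q$ is a complete invariant.
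\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the isomorphism problem for mixed $q$-Gaussian von Neumann algebras with finitely many generators, when some coefficients take the boundary values $\pm1$. The $q$-Gaussian variables go back to Bo\.zejko and Speicher~\cite{BS91}, and their versions with a symmetric matrix $Q=(q_{ij})_{i,j\in I}$ of parameters to~\cite{Spe93,BS94}. They are self-adjoint operators $W_i$ generating a tracial von Neumann algebra $(\Gamma_Q,\tau)$, and
\begin{equation}\label{eq:moments}
\tau(W_iW_jW_iW_j)=q_{ij}\quad(i\ne j),\qquad \tau(W_i^4)=2+q_{ii}.
\end{equation}
The distribution of the generators thus determines $Q$. The basic question is whether the von Neumann algebra does.

The center is now understood. Ricard~\cite{Ric05} proved factoriality for constant $q\in(-1,1)$ and at least two generators, Skalski and Wang~\cite{SW18} treated $\sup|q_{ij}|<1$, and Yang~\cite{Yan26} computed the center for all $Q$, including the boundary values. Beyond the center, a great deal of information can be lost. For finitely many generators and small coefficients, $\Gamma_Q$ is a free group factor, by Guionnet and Shlyakhtenko~\cite{GS14} and Nelson and Zeng~\cite{NZ16}. By the recent isomorphism of the free group factors~\cite{OAI26}, it then forgets even the number of generators. The non-isomorphism theorems of Caspers~\cite{Cas23} and of Ding and Yang~\cite{DY26} concern infinitely many generators.

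Rigidity is known at certain special boundary points. If $Q$ is the adjacency matrix of a graph $G$, then $\Gamma_Q$ is the von Neumann algebra $L(A_G)$ of the right-angled Artin group of $G$; see~\cite{LS26}. Graph products of von Neumann algebras have been studied in~\cite{CDD22,BCC24,DV25,HI25}. The work closest to ours is that of Horbez and Ioana~\cite{HI25}. They recover $G$ from $L(A_G)$ within the class of transvection-free graphs, and they compute fundamental groups and outer automorphism groups of certain graph products of II$_1$ factors. That theory rests on amalgamated free product decompositions, which need not survive when the zero entries of $Q$ are deformed.

We show that for almost every pattern of boundary entries, the algebra remembers the exact value of every coefficient. We use the complement of the strict graph of~\cite{Yan26}.

\begin{definition}\label{def:graph}
A real symmetric matrix $Q=(q_{ij})_{i,j\in I}$ is \emph{admissible} if $I$ is finite, $|q_{ij}|\le1$ and $|q_{ii}|<1$ for all $i,j$. It is \emph{nondegenerate} if for every $i$ there is $j\ne i$ with $0<|q_{ij}|<1$.

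The \emph{boundary graph} $G_b(Q)$ has vertex set $I$, with $i\sim j$ when $|q_{ij}|=1$. Put $\lk(i)=\{j:j\sim i\}$ and $\st(i)=\lk(i)\cup\{i\}$. A graph with at least two vertices is \emph{rigid} if
\begin{enumerate}
\item[(R1)] $\lk(v)\not\subseteq\st(w)$ whenever $v\ne w$;
\item[(R2)] the subgraph induced on $I\setminus\st(v)$ is connected for every $v$.
\end{enumerate}
\end{definition}

These are the conditions under which $\Out(A_G)$ is finite~\cite{Lau95}. Every cycle of length at least five is rigid. If the edges on $n$ vertices are chosen independently with probability $p\in(0,1)$, a union bound shows that rigidity fails with probability at most
\[
n^2\bigl(1-p(1-p)\bigr)^{n-2}+n^3\bigl(1-p^2(1-p)\bigr)^{n-3}\longrightarrow0;
\]
compare~\cite{CF12}. In our main result, the superscript $t$ denotes amplification.

\begin{theorem}\label{thm:main}
Let $Q$ and $Q'$ be admissible matrices on $I$ and $J$, with generators $W_v$ and $W'_k$. Assume that $G_b(Q)$ is rigid. Then $\Gamma_Q$ is a II$_1$ factor, and every isomorphism $\theta:\Gamma_Q\to(\Gamma_{Q'})^t$, $t>0$, has the following form.
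\begin{enumerate}
\item We have $t=1$, and there are a unitary $u\in\Gamma_{Q'}$ and a partition $J=\bigsqcup_{v\in I}J_v$ such that
\[
u\,\theta(\vN(W_v))\,u^*=\vN(W'_k:k\in J_v)\qquad(v\in I).
\]
The graph $G_b(Q')$ is obtained from $G_b(Q)$ by replacing each vertex $v$ with the clique $J_v$.
\item If $Q$ is nondegenerate, there is a bijection $\pi:I\to J$ such that
\[
u\,\theta(W_v)\,u^*=\pm W'_{\pi(v)},\qquad q'_{\pi(v)\pi(w)}=q_{vw}\qquad(v,w\in I).
\]
\end{enumerate}
Conversely, if a graph with at least two vertices is not rigid, then {\rm(1)} fails when $Q=Q'$ is its adjacency matrix.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $Q$ be admissible and nondegenerate, with rigid boundary graph.
\begin{enumerate}
\item For any admissible $Q'$, we have $\Gamma_Q\cong\Gamma_{Q'}$ if and only if $Q$ and $Q'$ agree up to a relabelling of the indices.
\item The fundamental group of $\Gamma_Q$ is trivial, and $\Out(\Gamma_Q)\cong\{\pm1\}^I\rtimes\Aut(Q)$, where $\Aut(Q)$ consists of the permutations preserving $Q$.
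\end{enumerate}
\end{corollary}

For example, take five generators indexed by $\mathbb Z/5\mathbb Z$, put $q_{i,i\pm1}=1$, and let all other entries equal $q$. The resulting factors, for $-1<q<1$, are pairwise not stably isomorphic. Yet for small $q$, any two of the five generators generate either an abelian algebra or $L(\mathbb F_2)$.

Theorem~\ref{thm:main}(1) also applies to right-angled Artin groups. For rigid $G$, the factor $L(A_G)$ has trivial fundamental group, and $L(A_G)\cong L(A_H)$ forces the finite graph $H$ to arise from $G$ by replacing vertices with cliques. We do not treat diagonal entries $\pm1$ or infinite index sets, and the theorem says nothing about isomorphisms between two algebras with constant coefficients.

The proof attaches to each subalgebra the set of letters whose degree is unbounded on it. Proposition~\ref{prop:escape} shows that this set governs Popa's intertwining relation. It is an analogue of the word length theorem of Ioana, Peterson and Popa~\cite{IPP08}, which we prove by hypercontractivity on the discrete cube. We combine it with the local decay estimates of~\cite{Ric05,SW18,Yan26} and with Popa's deformation proof of solidity~\cite{Pop07}, using Hilbert--Schmidt bounds as in~\cite{Shl04,Avs11}. This locates each $\theta(\vN(W_v))$. A Helly property for modules then produces one unitary that works for all $v$. Finally, $W_v$ is recovered as an eigenvector of a canonical completely positive map. The use of supports, of connected complements of stars, and of the Helly property is modelled on the theory of graph products and their standard cosets; compare~\cite{HH22,CDD22,HI25}.

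Section~\ref{sec:prelim} contains the Fock space estimates and the intertwining facts that we use. Section~\ref{sec:main} develops supports and the Helly property for all admissible matrices, and then proves the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{The mixed Fock construction}

Fix an admissible $Q$ and write $M=\Gamma_Q$. We refer to~\cite{BS94} and~\cite[Section~2]{Yan26} for the construction. The space $L^2(M)$ is the mixed Fock space, spanned by the tensors $e_{j_1}\otimes\cdots\otimes e_{j_n}$. The creation operators $l_i^*$ and $r_i^*$ attach $e_i$ on the left and on the right. Their adjoints $l_i,r_i$ are the annihilation operators, and all four have norm at most $(1-|q_{ii}|)^{-1/2}$. Left and right multiplication by $W_i$ are $l_i+l_i^*$ and $r_i+r_i^*$.

Let $d_j$ be the self-adjoint operator counting the occurrences of the letter $j$, and put $\Delta_i=\prod_jq_{ij}^{d_j}$, with $0^0=1$. Then
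\begin{equation}\label{eq:relations}
l_il_j^*=\delta_{ij}+q_{ij}l_j^*l_i,\qquad
l_ir_j^*=r_j^*l_i+\delta_{ij}\Delta_i,\qquad
l_j\Delta_i=q_{ij}\Delta_il_j,
\end{equation}
and the same relations hold with $l$ and $r$ interchanged. A \emph{polynomial} means a polynomial in the $W_i$. A \emph{Wick word} is a polynomial whose vector in $L^2(M)$ is a tensor $e_{j_1}\otimes\cdots\otimes e_{j_n}$. By the Wick formula, it acts on the left as a linear combination of products $l^*\cdots l^*l\cdots l$ in which each of $j_1,\dots,j_n$ is used once.

For $A\subseteq I$, put $M_A=\vN(W_i:i\in A)$. This is the mixed $q$-Gaussian algebra of the restricted matrix. The conditional expectation $E_A$ projects onto the tensors with all letters in $A$, so $E_AE_B=E_{A\cap B}$. In particular $M_A\cap M_B=M_{A\cap B}$, and $\tau(ab)=\tau(a)\tau(b)$ for $a\in M_A$ and $b\in M_B$ when $A\cap B=\emptyset$. We omit braces around singletons, and set
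\[
A^\perp=\bigcap_{i\in A}\lk(i),\qquad \st(A)=A\cup A^\perp,\qquad\emptyset^\perp=I.
\]

Let $M_A^0\subseteq M_A$ be the algebra fixed by all sign changes $W_i\mapsto\pm W_i$. The law of $W_i$ has no atoms~\cite{BKS97}. Hence $M_i^0=\vN(W_i^2)$ is diffuse and $\sgn(W_i)$ is a unitary. The $2^{|A|}$ ordered products of the signs with indices in $A$ normalize $M_A^0$ and form a basis of $M_A$ over $M_A^0$. If $i\sim j$, then $W_iW_j=q_{ij}W_jW_i$. Consequently $M_A^0$ commutes with $M_{A^\perp}$, and multiplication defines a unitary
\begin{equation}\label{eq:tensor}
L^2(M_A)\otimes L^2(M_{A^\perp})\longrightarrow L^2(M_{\st(A)}),
\end{equation}
under which both actions of $M_A^0$ are on the first leg.

If $i\ne j$ are not adjacent, then $M_{\{i,j\}}$ is a factor~\cite{SW18}. It is nonamenable, by Nou's theorem for strictly contractive Yang--Baxter deformations in dimension at least two~\cite{Nou04}. Therefore
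\begin{equation}\label{eq:nonamenable}
M_A\text{ has a nonzero amenable direct summand only if $A$ is a clique.}
\end{equation}

We will sometimes replace each letter $i$ by finitely many copies, giving a copy of $i$ and a copy of $j$ the coefficient $q_{ij}$, also when $i=j$. Let $\widetilde M$ be the resulting algebra, and let $H_i$ be the real span of the copies of $e_i$. Vectors $h_i\in H_i$ of norm at most one define a substitution $\pi_h:e_i\mapsto h_i$ on tensors. The definition of the Fock inner product gives
\begin{equation}\label{eq:copies}
\langle\pi_h\xi,\pi_{h'}\eta\rangle
=\Bigl\langle\prod_i\langle h_i,h_i'\rangle^{d_i}\xi,\eta\Bigr\rangle.
\end{equation}
For unit vectors $h_i$, the map $\pi_h$ is a trace-preserving embedding $M\to\widetilde M$. Likewise, $\prod_iO(H_i)$ acts on $\widetilde M$ by trace-preserving automorphisms.

\begin{lemma}\label{lem:fock}
Let $A,B,T\subseteq I$.
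\begin{enumerate}
\item $E_T(M_AM_B)$ lies in the $L^2$-closed span of $M_{A\cap T}M_{B\cap T}$.
\item For polynomials $x,y$, there are finitely many $a_s,b_s\in M_A$ such that
\[
\|E_B(xay)\|_2\le\sum_s\|E_{A\cap B}(a_sab_s)\|_2\qquad(a\in M_A).
\]
\item Let $x$ be a Wick word containing each letter $k$ exactly $m_k$ times, and let $y$ be a polynomial. On $L^2(M_A)$, the map $a\mapsto E_A(xay)$ is a finite sum of operators
\[
K\Bigl(\prod_{k\notin A}\Delta_k^{m_k}\Bigr)L,
\]
where $K$ is bounded and $L$ is a product of annihilation operators.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathcal V$ be the span of the tensors $\xi\otimes\eta$, where $\xi$ has letters in $A$ and $\eta$ has letters in $B$. It is invariant under $l_i$ and $l_i^*$ for $i\in A$. It therefore contains all products $ab$ of polynomials $a\in M_A$ and $b\in M_B$. These products span $\mathcal V$, by induction on the length of $\xi$ and the identity
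\[
e_i\otimes\xi\otimes\eta=W_i(\xi\otimes\eta)-l_i(\xi\otimes\eta).
\]
So $\mathcal V$ and $M_AM_B$ have the same closed span. Now $E_T$ fixes $\xi\otimes\eta$ if all its letters lie in $T$, and kills it otherwise.

(2) By~\eqref{eq:relations}, a word in creation and annihilation operators is a linear combination of \emph{normal words} $CDL$. Here $C$ is a product of creation operators, $D$ a product of operators $\Delta_i$, and $L$ a product of annihilation operators. The rewriting does not increase the number of annihilation operators. Since $E_BCD$ is either $CDE_B$ or zero,
\begin{equation}\label{eq:normal}
\|E_BCDLa\|_2\le\|C\|\,\|E_{A\cap B}La\|_2\qquad(a\in M_A).
\end{equation}
It suffices to bound $\|E_{A\cap B}La\|_2$ by a sum of the required kind. We may assume that all letters of $L$ lie in $A$, since otherwise $La=0$. Replace each $l_i$ in $L$ by $l_i+l_i^*$, and each $r_i$ by $r_i+r_i^*$. The result is a map $a\mapsto a_0ab_0$ with $a_0,b_0\in M_A$, and it differs from $L$ by words with fewer annihilation operators. Rewrite these as normal words, apply~\eqref{eq:normal} with $A\cap B$ in place of $B$, and use induction on the length of $L$.

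(3) Expand $x$ by the Wick formula. Terms in which a letter outside $A$ is created are killed by $E_A$. Each remaining term contains $l_k$ exactly $m_k$ times for every $k\notin A$. Write right multiplication by $y$ as a combination of products $r^*\cdots r^*r\cdots r$, and pass to normal words. For $k\notin A$, each $l_k$ either contracts with an $r_k^*$ and produces $\Delta_k$, or ends up in $L$. In the second case $L$ vanishes on $L^2(M_A)$.
\end{proof}

\subsection{Intertwiners and escaping sequences}

For $B\subseteq M$, put $B^\infty=B\bt B(\ell^2)$. Let $\eps_{ij}$ be the matrix units and $\Tr$ the trace on $M^\infty$. We identify $M$ with the corner at $1_M=1\otimes\eps_{11}$, and let $E_A$ and $d_j$ act entrywise. A \emph{subalgebra} will be a unital von Neumann subalgebra $P\subseteq pM^\infty p$, where $0<\Tr(p)<\infty$. We write $P^c=P'\cap pM^\infty p$. A subalgebra is \emph{regular} in an algebra containing it if its normalizing unitaries generate that algebra.

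Following Popa~\cite{Pop06}, write $P\prec B$ if $pL^2(M^\infty)1_B$ contains a nonzero $P$-$B$-bimodule of finite right dimension. Write $P\prec^sB$ if $Pz\prec B$ for every nonzero projection $z\in P^c$. For a unital $B\subseteq M$, an \emph{intertwiner} from $P$ to $B$ consists of a normal $*$-homomorphism $\psi:P\to B^\infty$ with $\Tr(\psi(p))<\infty$ and an element $V\in pM^\infty\psi(p)$ such that
\[
xV=V\psi(x)\qquad(x\in P).
\]
We use the following standard facts; see~\cite[Theorem~2.1 and Corollary~2.3]{Pop06}, \cite[Section~3]{Vae08} and~\cite[Lemma~2.4]{DHI19}.
\begin{enumerate}
\item[(I1)] For unital $B\subseteq M$, we have $P\prec B$ if and only if there is a nonzero intertwiner. This fails if and only if there are unitaries $u_n\in P$ with $\|E_B(a^*u_nb)\|_2\to0$ for all $a,b\in pM^\infty1_M$.
\item[(I2)] If $P_1\prec P_2$ and $P_2\prec^sP_3$, then $P_1\prec P_3$.
\item[(I3)] If $P_1\prec P_2$, then $P_2^c\prec P_1^c$.
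\end{enumerate}

Let $z$ be the supremum of the left supports of all intertwiners from $P$ to $B$. It commutes with the normalizer of $P$, so it is central in $P^c$. We have $Pz\prec^sB$ and $P(p-z)\not\prec B$. In particular, $P\prec^sB$ means that $z=p$, and this property passes to unital subalgebras of $P$. Since $M_T$ has a finite basis over $M_T^0$, the relations $P\prec M_T$ and $P\prec M_T^0$ are equivalent.

By polar decomposition, a nonzero intertwiner can be chosen to be a partial isometry. The support of $E_B(V^*V)$ commutes with $\psi(P)$. Cutting $\psi$ by it, without changing $V$, we can arrange that this support is $\psi(p)$. We then call the intertwiner \emph{reduced}.

Let $p,p'$ be projections of finite trace. A bounded sequence $(x_n)$ in $pM^\infty p'$ \emph{escapes in the letter $j$} if
\[
\|1_{[0,s]}(d_j)x_n\|_2\longrightarrow0\qquad\text{for every }s.
\]
It \emph{escapes in $S\subseteq I$} if it escapes in every $j\in S$. Weakly null unitaries of $M_j$ escape in $j$, because each homogeneous subspace of $L^2(M_j)$ is one-dimensional.

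\begin{lemma}\label{lem:basic}
If $(x_n)$ escapes in $j$, so does $(ax_nb)$ for all $a,b\in M^\infty$. In particular, if a sequence of unitaries of $P$ escapes in $j$, then $P\not\prec M_{I\setminus j}$.

If $(\psi,V)$ is a reduced intertwiner from $P$ to $M_T$ or $M_T^0$, and $u_n\in P$ are unitaries, then $(\psi(u_n))$ escapes in $j$ if and only if $(u_nV)$ does.
\end{lemma}

\begin{proof}
A finite matrix of polynomials changes $d_j$ by a bounded amount. Approximating $ap$, and then $p'b$, by such matrices in $\|\cdot\|_2$ proves the first assertion. The second follows from (I1).

Since $u_nV=V\psi(u_n)$, one direction of the last assertion follows as well. Conversely, suppose that $(u_nV)$ escapes. The expectation $E$ onto the target algebra commutes with $d_j$, so $E(V^*u_nV)=E(V^*V)\psi(u_n)$ escapes. Hence $f_\delta\psi(u_n)$ escapes, where $f_\delta=1_{[\delta,\infty)}(E(V^*V))$. Finally, $f_\delta\to\psi(p)$ in $\|\cdot\|_2$ as $\delta\to0$.
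\end{proof}

The next lemma extends the localization lemma of~\cite{Yan26} to arbitrary subalgebras.

\begin{lemma}\label{lem:control}
Let $\psi,\psi':P\to M_T^\infty$ be normal $*$-homomorphisms whose units have finite trace. Suppose that $(\psi(u_n))$ escapes in $S$ for some unitaries $u_n\in P$. If $w\in\psi(p)M^\infty\psi'(p)$ satisfies $\psi(x)w=w\psi'(x)$ for all $x\in P$, then $w\in M_{T\cup S^\perp}^\infty$.
\end{lemma}

\begin{proof}
Let $k\notin T\cup S^\perp$, and choose $j\in S$ with $|q_{kj}|<1$. The element $w_0=w-E_{I\setminus k}(w)$ satisfies the same relation as $w$, so
\[
E_T(w_0^*\psi(u_n)w_0)=E_T(w_0^*w_0)\psi'(u_n).
\]
The right side has constant norm $\|E_T(w_0^*w_0)\|_2$. We claim that the left side tends to zero. Approximate first $w_0^*$ and then $w_0$ in $\|\cdot\|_2$. This reduces the claim to $E_T(xa_ny)$, where $a_n$ is a fixed entry of $\psi(u_n)$, $x$ is a Wick word containing $k$, and $y$ is a polynomial. By Lemma~\ref{lem:fock}(3), it suffices to show that $\Delta_kLa_n\to0$ for each product $L$ of annihilation operators. This holds because $|\Delta_k|\le|q_{kj}|^{d_j}$ and $L$ lowers $d_j$ by a bounded amount. Thus $w\in M_{I\setminus k}^\infty$ for every $k\notin T\cup S^\perp$.
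\end{proof}

For a diffuse unital subalgebra $P\subseteq M_i$, these two lemmas give
\begin{equation}\label{eq:vertex}
P\prec M_T\iff i\in T,\qquad\text{and the normalizer of $P$ in $M$ lies in }M_{\st(i)}.
\end{equation}
Put $c(i)=\bigcap_{j\in\st(i)}\st(j)=\{m:\st(i)\subseteq\st(m)\}$. It follows that
\begin{equation}\label{eq:commutants}
(M_i^0)'\cap M=M_{\st(i)},\qquad M_{\st(i)}'\cap M\subseteq M_{c(i)}.
\end{equation}

\section{The support and rigidity theorems}\label{sec:main}

The first two subsections apply to every admissible matrix. Rigidity of the graph is used only in the third.

\subsection{Degree growth and the support of a subalgebra}

We begin with the converse of Lemma~\ref{lem:basic}.

\begin{proposition}\label{prop:escape}
Let $P\subseteq pM^\infty p$ and $S\subseteq I$. If $P\not\prec M_{I\setminus k}$ for every $k\in S$, then some sequence of unitaries of $P$ escapes in $S$.
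\end{proposition}

\begin{proof}
Otherwise there is $\delta>0$ such that
\begin{equation}\label{eq:noescape}
\sum_{k\in S}\langle4^{-d_k}u,u\rangle\ge\delta\qquad\text{for every unitary }u\in P.
\end{equation}
Let $n=2^m$. For $k\in S$, form $\widetilde M^{(k)}$ by replacing the letter $k$ with $n$ copies. A unit vector $h\in\R^n$ gives an embedding $\pi_{k,h}:M\to\widetilde M^{(k)}$ fixing the other letters. Put
\[
\pi_h=\bigoplus_{k\in S}\pi_{k,h}:M^\infty\longrightarrow
\mathcal A=\bigoplus_{k\in S}(\widetilde M^{(k)})^\infty,
\]
and give $\mathcal A$ the sum of the traces. Consider the spaces
\[
\cE_{h,h'}=\{w\in\pi_h(p)\mathcal A\pi_{h'}(p):
\pi_h(x)w=w\pi_{h'}(x)\text{ for all }x\in P\}.
\]

We first show that $\cE_{h,h'}=0$ when $h\perp h'$. Let $w$ be an element in the $k$th summand. After a rotation, $h$ and $h'$ are two copies $k_1,k_2$ of $k$. Put $A=(I\setminus k)\cup k_1$ and $B=(I\setminus k)\cup k_2$. Choose unitaries $u_s\in P$ as in (I1) for $P\not\prec M_{I\setminus k}$. Lemma~\ref{lem:fock}(2) and $L^2$-approximation give $\|E_B(w^*\pi_{k,h}(u_s)w)\|_2\to0$. This element equals $E_B(w^*w)\pi_{k,h'}(u_s)$, so $w=0$.

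Next suppose that $\langle h,h'\rangle\ge1/4$. By~\eqref{eq:copies} and~\eqref{eq:noescape}, every $\pi_h(u)\pi_{h'}(u)^*$ has trace at least $\delta$. The element of least $L^2$-norm in their closed convex hull is a contraction in $\cE_{h,h'}$ of trace at least $\delta$. Its polar part is a partial isometry in $\cE_{h,h'}$ whose support has trace at least $\delta$.

Now let $h,h'$ range over the cube $\Sigma=\{\pm n^{-1/2}\}^n$. The matrices with $(h,h')$ entry in $\cE_{h,h'}$ form a finite von Neumann algebra $\cE$. Write its center as $L^\infty(\Omega,\mu)$, where $\mu$ is given by the unnormalized trace. Let $g_h\ge0$ be the center-valued trace of the $h$th diagonal projection. We have shown that
\begin{equation}\label{eq:overlaps}
\int g_h\,d\mu=|S|\Tr(p),\qquad
g_hg_{h'}=0\ \text{ if }h\perp h',\qquad
\int\min(g_h,g_{h'})\,d\mu\ge\delta\ \text{ if }\langle h,h'\rangle\ge\tfrac14.
\end{equation}
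The characters of $(\mathbb Z/2\mathbb Z)^m$ form a subgroup of $\{\pm1\}^n$. Its cosets partition $\Sigma$ into orthonormal bases. Hence, for almost every $\omega$, the function $F_\omega(h)=g_h(\omega)^{1/2}$ is supported on a proportion at most $1/n$ of $\Sigma$.

Choose $h$ uniformly in $\Sigma$, and obtain $h'$ by changing each sign independently with probability $1/4$. Bonami's hypercontractive inequality~\cite{Bon70} states that $\mathbb E[F(h)F(h')]\le\|F\|_{3/2}^2$ for every real function $F$ on $\Sigma$, with norms taken in the uniform probability measure. Together with H\"older's inequality, it gives
\[
\mathbb E[F_\omega(h)F_\omega(h')]\le n^{-1/3}\|F_\omega\|_2^2.
\]
Integrating over $\Omega$ and using~\eqref{eq:overlaps}, we obtain
\[
\delta\,\mathbb P\bigl(\langle h,h'\rangle\ge\tfrac14\bigr)\le n^{-1/3}|S|\Tr(p).
\]
As $n\to\infty$, the inner product $\langle h,h'\rangle$ tends to $1/2$ in probability. This is a contradiction.
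\end{proof}

Say that $P$ is \emph{of pure type $S$} if $P\prec^sM_S$ and $P\not\prec M_{I\setminus j}$ for all $j\in S$. Such a $P$ contains unitaries escaping in $S$.

\begin{proposition}\label{prop:types}
For every $P\subseteq pM^\infty p$ there is a partition $p=\sum_{S\subseteq I}z_S$ into central projections of $P^c$, commuting with the normalizer of $P$, such that each nonzero $Pz_S$ is of pure type $S$.
\end{proposition}

\begin{proof}
Let $y_j$ be the supremum of the left supports of the intertwiners from $P$ to $M_{I\setminus j}$, and put
\[
z_S=\prod_{j\notin S}y_j\prod_{j\in S}(p-y_j).
\]
Only $Pz_S\prec^sM_S$ needs proof. Let $0\ne z\le z_S$ be a projection in $P^c$. Choose $T$ minimal with $Pz\prec M_T$, and a reduced intertwiner $(\psi,V)$ from $Pz$ to $M_T$ in which $V$ is a nonzero partial isometry.

For $j\in T$, we have $\psi(Pz)\not\prec M_{T\setminus j}$ inside $M_T^\infty$. Indeed, a nonzero intertwiner $V'$ there would give an intertwiner $VV'$ from $Pz$ to $M_{T\setminus j}$. It would be nonzero because $V'^*E_T(V^*V)V'\ne0$, contrary to minimality.

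Proposition~\ref{prop:escape}, applied to $M_T$, now gives unitaries $u_n\in Pz$ such that $(\psi(u_n))$ escapes in $T$. So does $u_nVV^*=V\psi(u_n)V^*$. Hence $PVV^*\not\prec M_{I\setminus j}$ for $j\in T$. Since $VV^*\le y_j$ for $j\notin S$, we conclude that $T\subseteq S$.
\end{proof}

We call the sets $S$ with $z_S\ne0$ the \emph{types} of $P$, and the $z_S$ its \emph{type projections}. Thus $P\prec M_T$ if and only if some type lies in $T$, and $P\prec^sM_T$ if and only if all types lie in $T$. The types of a diffuse algebra are nonempty.

\begin{lemma}\label{lem:solid}
If $P\not\prec M_{I\setminus j}$ for every $j\in I$, then $P^c$ is amenable.
\end{lemma}

\begin{proof}
Form $\widetilde M$ by adding one copy $i'$ of each letter $i$. Put $q_0=\max|q_{ii}|$, and choose $m\ge1$ with $|I|q_0^{2m}<1$. Let $\cH\subseteq L^2(\widetilde M)$ be the closed span of the Wick words containing every $i'$ at least $m$ times. It is an $M$-bimodule.

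The degree $n$ subspace of $L^2(M)$ has dimension at most $|I|^n$, and $\prod_i\Delta_{i'}^m$ has norm at most $q_0^{mn}$ on it. By Lemma~\ref{lem:fock}(3), the map $a\mapsto E_I(x^*ax)$ is therefore Hilbert--Schmidt on $L^2(M)$ for every Wick word $x\in\cH$. So the functional $a\otimes b^{\mathrm{op}}\mapsto\langle axb,x\rangle$ extends to a normal functional on $M\bt M^{\mathrm{op}}$. It follows that $\cH$ embeds in a multiple of the coarse bimodule $L^2(M)\otimes L^2(M)$. The same holds for its amplification $\cH^\infty\subseteq L^2(\widetilde M^\infty)$ over $M^\infty$.

Let $\alpha_s:M\to\widetilde M$ be given by $e_i\mapsto(\cos s)e_i+(\sin s)e_{i'}$. By~\eqref{eq:copies},
\[
\langle2^{-d_{i'}}\alpha_s(u),\alpha_s(u)\rangle
=\bigl\langle(1-\tfrac12\sin^2s)^{d_i}u,u\bigr\rangle.
\]
Using Proposition~\ref{prop:escape}, we can therefore choose unitaries $u_n\in P$ such that the distance from $\xi_n=\alpha_{1/n}(u_n)$ to $\cH^\infty$ tends to zero. For $b\in P^c$,
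\[
\|b\xi_n-\xi_nb\|_2\le2\|\alpha_{1/n}(b)-b\|_2\to0,\qquad
\langle b\xi_n,\xi_n\rangle=\Tr(b\,\alpha_{1/n}(p))\to\Tr(b).
\]
For finitely many $a_s,b_s\in P^c$, we obtain
\[
\Bigl|\sum_s\Tr(a_sb_s)\Bigr|
=\lim_n\Bigl|\sum_s\langle a_s\xi_nb_s,\xi_n\rangle\Bigr|
\le\Tr(p)\Bigl\|\sum_sa_s\otimes b_s^{\mathrm{op}}\Bigr\|_{\min}.
\]
This is Connes' criterion for amenability~\cite{Con76}.
\end{proof}

\begin{lemma}\label{lem:commutant}
Let $P$ be of pure type $S$, and let $(\psi,V)$ be a nonzero reduced intertwiner from $P$ to $M_S^0$. Put
\[
f=\psi(p),\qquad\cC=\psi(P)^c,\qquad D=(M_{S^\perp}^0\otimes1)f.
\]
Then $D$ commutes with $fM_S^\infty f$, it is a regular subalgebra of $\cC$, and $D'\cap\cC$ is amenable.
\end{lemma}

\begin{proof}
The first assertion holds because $S\subseteq(S^\perp)^\perp$. By Lemma~\ref{lem:basic}, $\psi(P)$ contains unitaries escaping in $S$. Lemma~\ref{lem:control} gives $\cC\subseteq M_{\st(S)}^\infty$. By~\eqref{eq:tensor}, $\cC$ is generated by $\psi(P)'\cap fM_S^\infty f$ and $(M_{S^\perp}\otimes1)f$. The first algebra commutes with $D$, and $D$ is regular in the second.

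For every $j\in\st(S)$, one of $\psi(P)$ and $D$ contains unitaries escaping in $j$. Lemma~\ref{lem:solid}, applied to $\psi(P)\vee D$ inside $M_{\st(S)}^\infty$, shows that $D'\cap\cC$ is amenable.
\end{proof}

\subsection{Invariant forms and the Helly property}

The following modules play the role of cosets $uM_T$.

\begin{definition}
Let $p\in M^\infty$ be a projection of finite trace. A subset of $pM^\infty1_M$ is \emph{full} if the left supports of its elements have supremum $p$. A \emph{$T$-form} of $p$ is a full, weakly closed subspace $X\subseteq pM^\infty1_M$ with $XM_T\subseteq X$ and $X^*X\subseteq M_T$.
\end{definition}

A form is closed under taking polar parts. Let $(x_i)$ be a maximal family of nonzero partial isometries in $X$ with orthogonal ranges. For $x\in X$, the element $x-\sum_ix_i(x_i^*x)$ lies in $X$, and so vanishes by maximality. Thus $\sum_ix_ix_i^*=p$. We call $(x_i)$ a \emph{basis} and put $\mathbf x=\sum_ix_i\eps_{1i}$. Then
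\begin{equation}\label{eq:basis}
X=\{y\in pM^\infty1_M:x_i^*y\in M_T\text{ for all }i\}.
\end{equation}
In particular, no $T$-form of $p$ properly contains another. The elements of $pM^\infty p$ preserving $X$ constitute the von Neumann algebra
\[
\End(X)=\mathbf xM_T^\infty\mathbf x^*\prec^sM_T.
\]
For $T\subseteq T'$, the weakly closed span of $XM_{T'}$ is a $T'$-form with the same basis, and it is preserved by $\End(X)$.

\begin{lemma}\label{lem:form}
Suppose that $\st(S)\subseteq T$ for every type $S$ of $P\subseteq pM^\infty p$. Then $P$ preserves exactly one $T$-form of $p$. This form is preserved by the normalizer of $P$. In particular, the algebra $\mathcal P$ generated by the normalizer, which contains $P^c$, satisfies $\mathcal P\prec^sM_T$.
\end{lemma}

\begin{proof}
Let $X$ be the weakly closed span of the sets $VM_T^\infty1_M$, where $V$ ranges over the intertwiners from $P$ to $M_T$. It is a $P$-$M_T$-bimodule, and it is full because $P\prec^sM_T$.

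We check that $V^*V'\in M_T^\infty$ for any two intertwiners $(\psi,V)$ and $(\psi',V')$. We may assume that $V=z_SV$ for a type $S$, and that $(\psi,V)$ is reduced. Choose unitaries $u_n\in P$ such that $(u_nz_S)$ escapes in $S$. By Lemma~\ref{lem:basic}, so does $(\psi(u_n))$. Since $\psi(x)V^*V'=V^*V'\psi'(x)$ and $S^\perp\subseteq T$, Lemma~\ref{lem:control} gives the claim. Hence $X$ is a $T$-form.

If $Y$ is another $P$-invariant $T$-form, its basis row $\mathbf y$ is an intertwiner for $x\mapsto\mathbf y^*x\mathbf y$. Thus $Y\subseteq X$, and so $Y=X$. If $u$ normalizes $P$, then $uX$ is a $P$-invariant $T$-form, so $uX=X$.
\end{proof}

\begin{lemma}[Helly property]\label{lem:helly}
Let $X_i$ be a $T_i$-form of $p$ for $1\le i\le n$. If all the intersections $X_i\cap X_j$ are full, then $\bigcap_iX_i$ is a $(\bigcap_iT_i)$-form of $p$.
\end{lemma}

\begin{proof}
Only fullness needs proof. It suffices to treat $n=3$, since we may then replace $X_1,X_2$ by their intersection and use induction. Write $X_{ij}$ and $X_{123}$ for the intersections.

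The orthogonal projection onto the $L^2$-closure of $X_i$ is $\Pi_i(\xi)=\mathbf xE_{T_i}(\mathbf x^*\xi)$, for any basis of $X_i$. It is right $M_{T_i}$-modular and maps $pM^\infty1_M$ onto $X_i$. A basis of the form $X_{ij}$ is a basis of both $X_i$ and $X_j$. Computing in this basis shows that $\Pi_i$ and $\Pi_j$ commute. Hence $\Pi_1(X_{23})\subseteq X_{123}$.

Take bases $(x_a)$ of $X_{23}$ and $(z_b)$ of $X_{13}$, and let $y\in X_{12}$. Then $x_a^*y\in M_{T_2}$. On the other hand,
\[
x_a^*y=\sum_b(x_a^*z_b)(z_b^*y)
\]
lies in the $L^2$-closed span of $M_{T_3}M_{T_1}$. Applying $E_{T_2}$ and Lemma~\ref{lem:fock}(1), we find that it lies in the closed span of $M_{T_2\cap T_3}M_{T_1}$. Therefore $y=\sum_ax_a(x_a^*y)$ lies in the closed span of $X_{23}M_{T_1}$. Since $\Pi_1y=y$, it lies in the closed span of $X_{123}M_{T_1}$. As $X_{12}$ is full, so is $X_{123}$.
\end{proof}

\subsection{Proof of the rigidity theorem}

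\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $M=\Gamma_Q$ and $N=\Gamma_{Q'}$. Condition (R1) gives
\begin{equation}\label{eq:stars}
\bigcap_{w\sim v}\st(w)=\{v\},\qquad\bigcap_{v\in I}\st(v)=\emptyset.
\end{equation}
By~\eqref{eq:commutants}, the diffuse algebra $M$ is a factor, and hence so is $N$. Extend $\theta$ to an identification $M^\infty=N^\infty$. The projection $1_M$ has trace $t$ when $1_N$ has trace one. Every subalgebra now has $M$-types, which are subsets of $I$, and $N$-types, which are subsets of $J$.

By~\eqref{eq:commutants}, the type projections of $M_v^0$ are central in $M_{\st(v)}$ and lie in $M_v$. Those of $N_k^0$ are central in $N_{\st(k)}$ and lie in $N_{c(k)}$.

\medskip
\noindent\textbf{Step 1.} \emph{Every $N$-type $S$ of $M_v^0$ is a clique.}

Apply Lemma~\ref{lem:commutant}, in $N$, to the part of $M_v^0$ of type $S$, with $V$ a partial isometry. We obtain $\psi,f,\cC$ and $D$. Let $c$ be the central support of $V^*V$ in $\cC$. Choose partial isometries $y_i\in\cC$ with $\sum_iy_i^*y_i=c$ and $y_iy_i^*\le V^*V$. Using the matrix units of $M^\infty$, put
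\[
U=\sum_i\eps_{i1}Vy_i,\qquad g=UU^*.
\]
Then $U^*U=c$ and $U\psi(x)=(x\otimes1)U$ for $x\in M_v^0$. Taking relative commutants gives
\[
g\in M_{\st(v)}^\infty,\qquad U\cC U^*=gM_{\st(v)}^\infty g.
\]
The algebra $D_1=UDU^*$ is regular in this corner and has amenable relative commutant there.

We work for the moment inside $M_{\st(v)}^\infty$. By regularity, the type projections of $D_1$ are central in the corner. After shrinking the central projection $c$, we may assume that $D_1$ is of pure type $A\subseteq\st(v)$. Put $B=A^\perp\cap\st(v)$. For every $w\in\st(v)$, Lemma~\ref{lem:form} gives
\[
M_w\prec gM_{\st(v)}^\infty g\prec^sM_{A\cup B}.
\]
By (I2) and~\eqref{eq:vertex}, we have $\st(v)=A\cup B$. Moreover $D_1\prec M_A^0$, so (I3) gives $M_B\prec D_1'\cap gM_{\st(v)}^\infty g$. The last algebra is amenable, so $M_B$ has an amenable summand. By~\eqref{eq:nonamenable}, $B$ is a clique. Every $w\in B$ therefore satisfies $\st(v)\subseteq\st(w)$, and (R1) gives $B\subseteq\{v\}$.

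Thus $A\supseteq\lk(v)$, and by~\eqref{eq:stars} we have $A^\perp\subseteq\{v\}$ in the whole graph. Since $D_1$ contains unitaries escaping in $A$, Lemma~\ref{lem:control} shows that $D_1'\cap gM^\infty g$ lies in $M_{\st(v)}^\infty$. It is therefore amenable. Conjugating back, we see that $D^c$ has the nonzero amenable corner $cD^cc$, and hence an amenable summand. Its unital subalgebra $fN_S^\infty f$ then has one too. By~\eqref{eq:nonamenable}, $S$ is a clique.

\medskip
\noindent\textbf{Step 2.} \emph{Let $S$ be an $N$-type of $M_v^0$. Then $N_k^0\prec M_v$ and $c(k)\subseteq S$ for every $k\in S$. If $w\sim v$ and $S'$ is an $N$-type of $M_w^0$, then $S'\subseteq S^\perp$.}

Let $z$ be the type projection of $S$, and consider any $m\in J$ with $\st(S)\subseteq\st(m)$. By Step~1, this includes every $m\in c(k)$ with $k\in S$, and in particular every $m\in S$. By Lemma~\ref{lem:form}, $M_v^0z$ preserves a unique $\st(m)$-form $X$ of $z$, and $M_{\st(v)}z\subseteq\End(X)$. Since $N_m^0$ is central in $N_{\st(m)}$, the formula $\rho(b)=\mathbf x(b\otimes1)\mathbf x^*$ defines a normal unital homomorphism from $N_m^0$ to the center of $\End(X)$. It satisfies
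\begin{equation}\label{eq:rho}
\rho(b)x=xb\qquad(b\in N_m^0,\ x\in X).
\end{equation}
Its range commutes with $M_{\st(v)}z$, and so lies in $M_vz$. For $0\ne x\in X$, equation~\eqref{eq:rho} shows that $x^*M_v$ is an $N_m^0$-$M_v^0z$-bimodule with two generators on the right. Hence
\[
N_m^0\prec M_v^0z\prec^sN_S,
\]
and $m\in S$. This proves the first assertion.

Now let $z'\in M_w$ be the type projection of $S'$. The projections $z,z'$ commute, and $\tau(zz')=\tau(z)\tau(z')>0$. By Lemma~\ref{lem:form}, $M_w^0z\subseteq M_{\st(v)}z\prec^sN_{\st(S)}$. Cutting by $zz'$ gives $M_w^0z'\prec N_{\st(S)}$, so $S'\subseteq\st(S)$.

It remains to exclude $m\in S\cap S'$. For such an $m$, construct $X,\rho$ for $(v,S)$ and $X',\rho'$ for $(w,S')$. Both $z'X$ and $zX'$ are $\st(m)$-forms of $zz'$. They are preserved by $M_v^0zz'$, which is of pure type $S$, so they coincide. By~\eqref{eq:rho} and fullness, $\rho(b)z'=\rho'(b)z$. Applying $E_v$ yields
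\[
\tau(z')\rho(b)=\tau(\rho'(b))z.
\]
Thus $\rho$ is a normal character of the diffuse algebra $N_m^0$, which is impossible.

\medskip
\noindent\textbf{Step 3.} \emph{If $k$ belongs to an $N$-type $S$ of $M_v^0$, then $N_k^0$ is of pure $M$-type $\{v\}$.}

Let $A$ be an $M$-type of $N_k^0$. Its projection $y$ lies in $N_S$, by Step~2. Take $w\sim v$, an $N$-type $S'$ of $M_w^0$, and $k'\in S'$. By Step~2, $\{w\}$ is an $M$-type of $N_{k'}^0$, with a projection $y'\in N_{S'}$. Since $k\sim k'$, Lemma~\ref{lem:form} gives
\[
N_k^0y'\subseteq N_{\st(k')}y'\prec^sM_{\st(w)}.
\]
The projection $y$ is central in $N_{\st(k)}$, which contains $y'$. Also $yy'\ne0$, because $S\cap S'=\emptyset$. Cutting by $yy'$ gives $A\subseteq\st(w)$. This holds for every $w\sim v$, so $A=\{v\}$ by~\eqref{eq:stars}.

\medskip
Let $J_v$ be the union of the $N$-types of $M_v^0$, and let $\sigma(k)$ be the union of the $M$-types of $N_k^0$. All these sets are nonempty. We claim that
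\begin{gather}
J_v=\{k\in J:\sigma(k)=\{v\}\},\qquad J_w\subseteq J_v^\perp\quad(w\sim v),\label{eq:blocks}\\
\sigma(k)\subseteq\st(v)\quad\text{if }k\in\st(S)\text{ for an $N$-type $S$ of }M_v^0.\label{eq:sigma}
\end{gather}
If $\sigma(k)=\{v\}$, then $N_k^0\prec M_v^0\prec^sN_{J_v}$, so $k\in J_v$. The rest of~\eqref{eq:blocks} is contained in Steps~2 and~3. For~\eqref{eq:sigma}, choose $m\in S$. By Steps~1 and~3 and Lemma~\ref{lem:form}, we have $N_k^0\subseteq N_{\st(m)}\prec^sM_{\st(v)}$.

\medskip
\noindent\textbf{Step 4.} \emph{The number $t$ is an integer $n$, and after conjugation $\theta(M_v)\subseteq N_{J_v}\otimes\mathbb M_n(\C)$ for all $v$.}

For $a\in I$, put $T_a=\{k\in J:a\notin\sigma(k)\}$. If $v\notin\st(a)$, then~\eqref{eq:sigma} gives
\begin{equation}\label{eq:Ta}
\st(S)\subseteq T_a\qquad\text{for every $N$-type $S$ of }M_v^0.
\end{equation}
So $M_v^0$ preserves a unique $T_a$-form $X_{a,v}$ of $1_M$, and $M_{\st(v)}$ preserves it too. If $v\sim v'$ both lie outside $\st(a)$, then $X_{a,v}$ is preserved by $M_{v'}^0$ and hence equals $X_{a,v'}$. By (R2), the form $X_a=X_{a,v}$ does not depend on $v$. By (R1), every $w\ne a$ has a neighbor outside $\st(a)$. Therefore $M_{I\setminus a}\subseteq\End(X_a)$.

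Let $a\ne b$, put $P=M_{I\setminus\{a,b\}}$, and let $S$ be an $N$-type of $P$. Since $P$ preserves $X_a$, we have $S\subseteq T_a$. Choose a neighbor $v$ of $b$ outside $\st(a)$. Then $M_v^0\subseteq P\prec N_S$, so $S$ contains an $N$-type $S_0$ of $M_v^0$. By~\eqref{eq:Ta}, $S^\perp\subseteq S_0^\perp\subseteq T_a$. Interchanging $a$ and $b$, we obtain $\st(S)\subseteq T_a\cap T_b$.

By Lemma~\ref{lem:form}, $P$ preserves a $(T_a\cap T_b)$-form. By uniqueness, its extensions to $T_a$ and $T_b$ are $X_a$ and $X_b$. Thus $X_a\cap X_b$ is full.

Since $\bigcap_aT_a=\emptyset$, Lemma~\ref{lem:helly} shows that $\bigcap_aX_a$ is an $\emptyset$-form of $1_M$. A basis of it satisfies $x_i^*x_j=\delta_{ij}1_N$ and $\sum_ix_ix_i^*=1_M$. So $t$ is the number $n$ of basis elements. This is also a basis of every $X_a$. Replace $\theta$ by $\mathbf x^*\theta(\cdot)\mathbf x$. It is now an isomorphism onto $N\otimes\mathbb M_n(\C)$ that maps $M_{I\setminus a}$ into $N_{T_a}\otimes\mathbb M_n(\C)$. By~\eqref{eq:blocks-free}, stated next, the assertion follows:
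\begin{equation}\label{eq:blocks-free}
\bigcap_{a\ne v}T_a=\{k:\sigma(k)=\{v\}\}=J_v.
\end{equation}

\medskip
\noindent\textbf{Step 5.} \emph{Proof of {\rm(1)}.}

The sets $J_v$ are disjoint, and they cover $J$ because $\theta$ is onto. Let $k\in J_v$. By~\eqref{eq:blocks} and Step~4, $N_k^0\otimes1$ commutes with $\theta(M_w^0)$ for every $w\sim v$. By~\eqref{eq:commutants} and~\eqref{eq:stars}, it is a diffuse subalgebra of $\theta(M_v)$. Taking its commutant and using~\eqref{eq:vertex}, we get
\begin{equation}\label{eq:starinclusion}
N_{\st(k)}\otimes\mathbb M_n(\C)\subseteq\theta(M_{\st(v)})\qquad(k\in J_v).
\end{equation}
Intersecting over $v$ gives $1\otimes\mathbb M_n(\C)\subseteq\C1$, so $n=1$.

For $w\sim v$, apply~\eqref{eq:starinclusion} to an element of $J_w$. This gives $N_{J_v}\subseteq\theta(M_{\st(w)})$. Intersecting over $w\sim v$ gives $N_{J_v}=\theta(M_v)$. This algebra is abelian, so $J_v$ is a clique by~\eqref{eq:moments}. Finally, $J_v$ and $J_w$ are completely joined when $w\sim v$, by~\eqref{eq:blocks}. There are no edges between them when $w\notin\st(v)$, by~\eqref{eq:starinclusion}.

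\medskip
\noindent\textbf{Step 6.} \emph{Proof of {\rm(2)}.}

Fix $v$, and choose $w\ne v$ with $0<|q_{vw}|<1$. By~\eqref{eq:relations}, the map $x\mapsto E_v(W_wxW_w)$ on $L^2(M_v)$ equals $q_{vw}^{d_v}$. Its eigenvalues $q_{vw}^m$, $m\ge0$, are distinct and simple. The corresponding eigenvectors are $h_m(W_v)$, where $h_m$ is a polynomial of degree $m$ and $h_1(W_v)=W_v$.

Under $\theta$, this map becomes
\[
\Phi(x)=E_{J_v}(bxb),\qquad x\in L^2(N_{J_v}),\quad b=\theta(W_w)\in N_{J_w}.
\]
Multiplication by $b$ on either side does not change the number of letters $k\in J_v$. So $\Phi$ commutes with the spectral projections of these operators $d_k$. It follows that $a=\theta(W_v)$, which spans an eigenspace of $\Phi$, is a joint eigenvector of them. In particular, $a$ is a nonconstant polynomial in the $W'_k$, $k\in J_v$.

In the other direction, each $W'_k$ with $k\in J_v$ spans a joint eigenspace of the same operators. It is therefore an eigenvector of $\Phi$, and so a scalar multiple of some $h_m(a)$. The commuting variables $W'_k$, $k\in J_v$, are independent and have atomless laws, so they satisfy no polynomial relation. Comparing degrees gives $m\deg a=1$. Since $a$ is self-adjoint and $\|a\|_2=1$, we get $a=\pm W'_k$. This holds for every $k\in J_v$, so $J_v$ is a singleton $\{\pi(v)\}$. The equality of the coefficients follows from~\eqref{eq:moments}.

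\medskip
\noindent\textbf{The converse.} Let $Q=Q'$ be the adjacency matrix of a graph $G$. Then $M=L(A_G)$, with $M_v$ generated by the standard group generator $g_v$; see~\cite[Proposition~3.5]{LS26}. If (1) holds for an automorphism, then each $J_v$ is a singleton, by counting.

Suppose that $\lk(v)\subseteq\st(w)$ for some $v\ne w$. There is a group automorphism sending $g_v$ to $g_vg_w$ and fixing the other generators. Let $a,b\in A_G$ and $i\in I$. Passing to the abelianization shows that $a(g_vg_w)^nb\notin\langle g_i\rangle$ for large $n$. By (I1), the image of $M_v$ is not conjugate to any $M_i$.

Suppose instead that $w$ and $w'$ lie in different components of $I\setminus\st(v)$. Let $\theta$ conjugate the generators in the component of $w$ by $g_v$, and fix the others. If $u$ were as in (1), then by~\eqref{eq:vertex} the unitary $ug_v$ would normalize $M_w$ and $u$ would normalize $M_{w'}$. Again by~\eqref{eq:vertex}, both would lie in $M_{I\setminus v}$. This contradicts $g_v\notin M_{I\setminus v}$.
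\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Theorem~\ref{thm:main} gives (1) and the triviality of the fundamental group. It also shows that the homomorphism $\{\pm1\}^I\rtimes\Aut(Q)\to\Out(\Gamma_Q)$ is onto. Suppose that a signed permutation is implemented by a unitary $u$. By~\eqref{eq:vertex}, the permutation is trivial and $u\in M_{\st(v)}$ for every $v$. By~\eqref{eq:stars}, $u$ is scalar, so all the signs are trivial as well.
\end{proof}

\end{document}
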